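# Exotic spheres with positive curvature and almost maximal diameter

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Durán and Püttmann study metrics on the Gromoll–Meyer sphere for which all geodesics from one point refocus at a second point. They ask whether this behaviour can be combined with nonnegative curvature. Three larger questions lie behind their paper.

1. Which exotic spheres admit positive sectional curvature?
2. By Grove–Shiohama (1977), a closed manifold with $\sec\ge1$ and $\operatorname{diam}>\pi/2$ is homeomorphic to a sphere. Must it be diffeomorphic to one?
3. By Perelman's stability theorem (1991), closed manifolds with a uniform lower curvature bound that converge without collapse to a compact space are eventually homeomorphic. Must they eventually be diffeomorphic?

**Previous results.** Nonnegative curvature was constructed on one exotic 7-sphere by Gromoll–Meyer (1974), on the Milnor spheres by Grove–Ziller (2000), and on all homotopy 7-spheres by Goette–Kerin–Shankar (2020). Petersen–Wilhelm (2008 preprint) announced positive curvature on the Gromoll–Meyer sphere.

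I also recall 2026 preprints giving positive curvature on all homotopy 7-spheres (He–Liu–Yau) and on Sperança's spheres in dimensions 8 and 10 (Galaz-García). I could not check these attributions. I treat those results as known, but do not use them.

I know of no construction of even nonnegatively curved exotic spheres in infinitely many dimensions. To my knowledge, all known simply connected closed manifolds of positive curvature above dimension 24 are diffeomorphic to rank one symmetric spaces. For Questions 2 and 3, I know only affirmative results under extra hypotheses, such as those of Grove–Wilhelm and Pro–Wilhelm.

**New results.** Let $\Theta_n$ be the group of oriented homotopy $n$-spheres.

> **Main Theorem.** For every $m\ge2$ there are a subgroup $\Gamma_{4m-1}\subset\Theta_{4m-1}$ and a number $c\in(0,1)$ with the following properties.
>
> **(a)** Every $\Sigma\in\Gamma_{4m-1}$ carries a sequence of smooth metrics with $\sec\ge1$ and $\operatorname{diam}\to\pi$. The sequence converges without collapse, in the Gromov–Hausdorff sense, to the spherical suspension of the round sphere $S^{4m-2}(c)$ of radius $c$.
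>
> **(b)** $\Gamma_{4m-1}$ contains an element of order $4$. Moreover, $\Gamma_7=\Theta_7\cong\mathbb Z/28$, the group $\Gamma_{11}$ has index at most $2$ in $\Theta_{11}\cong\mathbb Z/992$, and the orders of the groups $\Gamma_{4m-1}$ are unbounded.

> **Corollary.**
> 1. Positively curved exotic spheres exist in every dimension $7,11,15,\dots$
> 2. In each of these dimensions the differentiable diameter sphere theorem is false, even for $\operatorname{diam}>\pi-\varepsilon$ and a lower volume bound independent of $\varepsilon$.
> 3. The differentiable version of Perelman's stability theorem is false in every dimension $n\ge7$.

*Proof of the Corollary.* Parts 1 and 2 are immediate. For part 3, let $\Sigma$ be an exotic 7-sphere. Alternate the sequences on $\Sigma$ and $S^7$, and multiply by a fixed flat torus $T^k$.

Suppose $\Sigma\times T^k\cong S^7\times T^k$ with $k\ge1$. After composing with an automorphism of $T^k$, the diffeomorphism is the identity on $\pi_1$. Passing to infinite cyclic covers gives an $h$-cobordism between $\Sigma\times T^{k-1}$ and $S^7\times T^{k-1}$. It is trivial because $\mathrm{Wh}(\mathbb Z^{k-1})=0$. Induction gives $\Sigma\cong S^7$, a contradiction. ∎

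**Method and credit.** The main step shows that certain exotic diffeomorphisms of $S^n$ preserve the path component of the round metric among positively curved metrics. The exotic gluing can then be placed in an arbitrarily small ball.

The quotient construction comes from Cheeger, Gromoll–Meyer, Durán–Püttmann–Rigas and Sperança. Balancing a Hessian against the derivative of a bundle's curvature goes back to Strake–Walschap and Tapp. As I recall, the 2026 preprints combine a small concave fibre radius on one disc with a long thin second disc, and §3 adapts that idea. The slow neck in §4 is in the spirit of Gromov–Lawson and Perelman. The invariant in §5 is that of Eells–Kuiper.

## 2. The group $\Gamma$ and twists

For $n\ge5$, theorems of Smale and Cerf give an isomorphism
$$\pi_0\mathrm{Diff}^+(S^n)\cong\Theta_{n+1},\qquad \sigma\mapsto\Sigma_\sigma=D^{n+1}\cup_\sigma D^{n+1}.$$
This group is finite by Kervaire–Milnor. It acts on the set of path components of the space of metrics with $\sec>0$ on $S^n$. Define $\Gamma_{n+1}$ to be **the stabilizer of the component of the unit round metric $g_0$**.

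Let $G=\mathrm{Sp}(1)$, with its unit round metric, and let $\mathfrak g=\operatorname{Im}\mathbb H$. Let $V$ be an orthogonal representation of $G$ of dimension $n$. A **twist** is a smooth map $\theta:V\to G$, equal to $1$ outside a compact set, such that
$$\theta(av)=a\theta(v)a^{-1}\qquad(a\in G).$$
Put $\sigma_\theta(v)=\theta(v)v$. Then $\sigma_\theta\circ\sigma_{\theta'}=\sigma_{\theta'\theta}$. Hence $\sigma_\theta$ is a compactly supported diffeomorphism, and $\sigma_\theta^j=\sigma_{\theta^j}$. It defines a mapping class of $S^n=V\cup\infty$.

> **Theorem 1.** For every representation $V$ and every twist $\theta$, the class of $\sigma_\theta$ lies in $\Gamma_{n+1}$.

## 3. Proof of Theorem 1

Let $G$ act isometrically on a closed manifold $(B,g)$. Let $r>0$ be an invariant function, and let $A$ be a $\mathfrak g$-valued 1-form with $a^*A=\mathrm{Ad}_aA$. On $B\times G$ put
$$\omega=q^{-1}dq+\mathrm{Ad}_{q^{-1}}A,\qquad \hat g=g+r^2|\omega|^2.$$
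The action $a\star(v,q)=(av,aq)$ is free and isometric. The map $(v,q)\mapsto q^{-1}v$ identifies its quotient with $B$. Call the quotient metric $g_{A,r}$. By O'Neill's formula, it is positively curved wherever $\hat g$ is positively curved on $\star$-horizontal planes.

For an equivariant $\theta:B\to G$, the map $(v,q)\mapsto(v,\theta(v)q)$ commutes with $\star$ and induces $\sigma_\theta^{-1}$ on the quotient. It pulls the connection $A=0$ back to $A=\theta^{-1}d\theta$. Therefore
$$g_{\theta^{-1}d\theta,\,r}=(\sigma_\theta^{-1})^*g_{0,r}.\tag{1}$$

We will take $r=\delta e^{-\delta^2f}$, with $f$ fixed and $\delta\to0$. Then
$$-r^{-1}\operatorname{Hess}r=\delta^2\operatorname{Hess}f-\delta^4df^2.\tag{2}$$

### The curvature of $\hat g$

Let $X,Y,Z$ be $\omega$-horizontal lifts of vector fields on $B$. Let $\xi,\eta,\zeta\in\mathfrak g$ also denote the fundamental fields of right multiplication. Let $\Omega$ be the curvature of $\omega$, and set
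$$g(\Omega_\xi X,Y)=\langle\Omega(X,Y),\xi\rangle,\qquad N=\nabla\log r,\qquad N_X=g(N,X).$$
The Koszul formula gives
$$\begin{aligned}
\nabla_XY&=\nabla^B_XY-\tfrac12\Omega(X,Y),\\
\nabla_X\xi=\nabla_\xi X&=\tfrac{r^2}2\Omega_\xi X+N_X\xi,\\
\nabla_\xi\eta&=\tfrac12[\xi,\eta]-r^2\langle\xi,\eta\rangle N.
\end{aligned}$$
Differentiate, using the Bianchi identities and $\xi\cdot\Omega(X,Y)=-[\xi,\Omega(X,Y)]$:
$$\begin{aligned}
R(X,Y,Y,X)&=R^B(X,Y,Y,X)-\tfrac34r^2|\Omega(X,Y)|^2,\\
R(X,Y,Z,\xi)&=\tfrac{r^2}2\big\langle(D_Z\Omega)(X,Y)+2N_Z\Omega(X,Y)-N_X\Omega(Y,Z)+N_Y\Omega(X,Z),\xi\big\rangle,\\
R(X,\xi,\eta,Y)&=-r\langle\xi,\eta\rangle\operatorname{Hess}r(X,Y)-\tfrac{r^2}4\langle\Omega(X,Y),[\xi,\eta]\rangle+\tfrac{r^4}4g(\Omega_\eta X,\Omega_\xi Y),\\
R(X,Y,\xi,\eta)&=R(Y,\xi,\eta,X)-R(X,\xi,\eta,Y),\\
R(\xi,\eta,\zeta,X)&=\tfrac{r^4}2\big\langle\Omega(N,X),\langle\xi,\zeta\rangle\eta-\langle\eta,\zeta\rangle\xi\big\rangle,\\
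R(\xi,\eta,\eta,\xi)&=r^2(1-|\nabla r|^2)|\xi\wedge\eta|^2.
\end{aligned}\tag{3}$$

Consider the plane spanned by $X+\xi/r$ and $Y+\eta/r$, and let $\mathcal K$ be its unnormalized curvature. In orthonormal frames, the horizontal, mixed and vertical parts of its bivector are
$$h=X\wedge Y,\qquad z=X\otimes\eta-Y\otimes\xi,\qquad w=\xi\wedge\eta.$$

**Lemma 2.** *Let $B_0\subset B$ be a compact domain on which $\sec\ge1$. There is $\Lambda>0$, depending only on $g|_{B_0}$ and $A|_{B_0}$, with the following property. If $\operatorname{Hess}f\ge\Lambda g$ on $B_0$, then for all small $\delta$ and all $\tau\in[0,1]$, the metric $\hat g$ defined by $\tau A$ and $r=\delta e^{-\delta^2f}$ has $\sec>0$ over $B_0$.*

*Proof.* Below, $C$ is independent of $f,\delta,\tau$. The terms $o(1)$ and $O(\cdot)$ refer to $\delta\to0$ with $f$ fixed, and are uniform in $\tau$.

We have $r/\delta\to1$ and $N=O(\delta^2)$. The bracket term in the third line of (3), evaluated on $(z,z)$, equals $-\frac12\langle\Omega(X,Y),[\xi,\eta]\rangle$. It is therefore $O(1)|h||w|$. Thus (2) and (3) give
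$$\begin{aligned}
\mathcal K\ge{}&(1-o(1))|h|^2+(\Lambda-C-o(1))\delta^2|z|^2+(1-o(1))\delta^{-2}|w|^2\\
&-(C+o(1))\delta|h||z|-O(1)|h||w|-O(\delta^3)|z||w|.
\end{aligned}$$
With $\alpha=|h|$, $\beta=\delta|z|$ and $\gamma=|w|/\delta$, this becomes
$$\mathcal K\ge\alpha^2-C\alpha\beta+(\Lambda-C)\beta^2+\gamma^2-o(1)(\alpha^2+\beta^2+\gamma^2).$$
Take $\Lambda=C^2+C+1$. ∎

A closed manifold has no strictly convex function. Where $A=0$, however, a weaker condition suffices. Let $K_1,K_2,K_3$ be the Killing fields on $B$ of an orthonormal basis $\epsilon_1,\epsilon_2,\epsilon_3$ of $\mathfrak g$. For orthonormal $X,Y$ put
$$T_i=g(Y,K_i)X-g(X,K_i)Y.$$

**Lemma 3.** *Suppose that $\sec_g>0$ and that the invariant function $f$ satisfies*
$$\sec_g(X,Y)+\sum_i\operatorname{Hess}f(T_i,T_i)>0\tag{$*$}$$
*for all orthonormal $X,Y$. Then for small $\delta$, the metric $g_{0,r}$ with $r=\delta e^{-\delta^2f}$ is joined to $g$ by a path of positively curved metrics.*

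*Proof.* Every $\star$-orbit meets $B\times\{1\}$. There, $X+\xi/r$ is $\star$-horizontal exactly when $\xi=-r^{-1}\sum g(X,K_i)\epsilon_i$. So every $\star$-horizontal plane has a basis with $X,Y$ orthonormal, and then $z=-r^{-1}\sum T_i\otimes\epsilon_i$.

Since $\Omega=0$, formulas (2) and (3) give
$$\mathcal K=\sec_g(X,Y)+\frac{\delta^2}{r^2}\sum_i(\operatorname{Hess}f-\delta^2df^2)(T_i,T_i)+\frac{1-|\nabla r|^2}{r^2}|w|^2.$$
For small $\delta$ the last term is nonnegative. The other terms converge uniformly to the left side of $(*)$.

Condition $(*)$ also holds for $\tau f$, uniformly in $\tau\in[0,1]$. This joins $g_{0,r}$ to $g_{0,\delta}$. For every constant radius we have $\mathcal K\ge\sec_g(X,Y)>0$. Letting that constant increase to infinity joins $g_{0,\delta}$ to $g$; this is Cheeger's deformation. ∎

**Lemma 4.** *Given $V$ and $\Lambda>0$, there are a smooth positively curved metric*
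$$g=dt^2+F(t)^2g_{S(V)},\qquad 0\le t\le L,$$
*on $S^n$ and a smooth function $f=f(t)$ such that $(*)$ holds everywhere, while $F=\sin t$ and $\operatorname{Hess}f\ge\Lambda g$ for $t\le1$.*

*Proof.* Let $0<\rho<\frac12$, and put $t_1=1+1/\rho$ and $L=t_1+\rho\arccos\rho$. Set
$$F=\sin t\ \text{ on }[0,1],\qquad F=\rho\sin\frac{L-t}{\rho}\ \text{ on }[t_1,L].$$
Then $F'(1)=\cos1$ and $F'(t_1)=-\rho$. The chord over $[1,t_1]$ has slope in $(-\rho,0)$, so $F$ extends smoothly over this interval with $F''<0$. There, concavity gives $-\rho\le F'\le\cos1$ and $F\le2$. The curvatures $-F''/F$ and $(1-F'^2)/F^2$ are positive.

Fix a smooth cutoff $\chi$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Choose a smooth $f'$ that

- equals $2\Lambda\sin t$ on $[0,1]$;
- is nondecreasing on $[1,2]$ and equals $2\Lambda$ on $[2,t_1]$;
- equals $2\Lambda\chi((L-t)/\rho)$ on $[t_1,L]$.

The Hessian of $f$ has radial eigenvalue $f''$ and angular eigenvalue $f'F'/F$. The fields $K_i$ are angular, and $\sum|K_i|^2\le C_1F^2$, with $C_1$ depending only on $V$.

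On $[0,1]$ we have $\operatorname{Hess}f=2\Lambda\cos t\cdot g\ge\Lambda g$, so $(*)$ holds.

On $[1,t_1]$, choose a basis of the plane of the form $X=\cos\vartheta\,\partial_t+\sin\vartheta\,X'$ and $Y$, with $X',Y$ angular and orthonormal. The angular part of $T_i$ has length at most $|\sin\vartheta||K_i|$. Since $f''\ge0$, the left side of $(*)$ is at least
$$\cos^2\vartheta\,\frac{-F''}{F}+\sin^2\vartheta\Big(\frac{\sin^21}{4}-4C_1\Lambda\rho\Big).$$
This is positive for small $\rho$.

On $[t_1,L]$ we have $\sec_g=\rho^{-2}$, $|\operatorname{Hess}f|=O(\Lambda/\rho)$ and $\sum|T_i|^2\le C_1\rho^2$. So $(*)$ again holds for small $\rho$. ∎

*Proof of Theorem 1.* Rescaling $V$ changes $\sigma_\theta$ by an isotopy, so assume that $\theta$ is supported in $\{|v|<1\}$. With $t=|v|$, give $B_0=\{t\le1\}$ the metric $dt^2+\sin^2t\,g_{S(V)}$. Put $A=\theta^{-1}d\theta$.

First choose $\Lambda$ by Lemma 2; it depends only on these data. Then choose $g$ and $f$ by Lemma 4. Finally choose $\delta$ small enough for Lemmas 2 and 3.

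The metric $g$ is joined to $g_0$ through positive curvature: rescale so that $L=\pi$, and interpolate the warping function linearly with $\sin t$. By Lemma 3, $g_{0,r}$ lies in the same component.

Each metric $g_{\tau A,r}$, $0\le\tau\le1$, is positively curved. On $B_0$ this follows from Lemma 2, and outside $B_0$ the metric equals $g_{0,r}$. By (1), this path ends at $(\sigma_\theta^{-1})^*g_{0,r}$. Hence $\sigma_\theta$ preserves the round component. ∎

## 4. Proof of part (a)

Let $\sigma\in\Gamma_{n+1}$. Choose a smooth path $h_s$, $0\le s\le1$, from $g_0$ to $\sigma^*g_0$, constant near its ends, with $\sec h_s\ge\kappa>0$. Fix $a\in(0,1)$ with $a^2\le\kappa/2$.

**A neck.** For small $b>0$, consider
$$dt^2+a^2t\,h_{b\log t},\qquad 1\le t\le T:=e^{1/b}.\tag{4}$$
The slices have shape operator $\mathcal S=\frac1{2t}(I+b\,h_s^{-1}\partial_sh_s)$. Uniformly in $t$, for small $b$:

- the radial curvature operator is $-\mathcal S'-\mathcal S^2=\frac1{4t^2}(I+O(b))\ge\frac1{8t^2}$;
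- by the Gauss equation, tangential curvatures are at least $\frac{\kappa}{a^2t}-\frac1{t^2}\ge\frac\kappa{2a^2t}$;
- by the Codazzi equation, components with exactly one radial entry are bounded by $Cb/(at^{3/2})$.

A plane at angle $\vartheta$ to $\partial_t$ therefore has curvature at least
$$\frac{\cos^2\vartheta}{8t^2}-\frac{2Cb|\cos\vartheta\sin\vartheta|}{at^{3/2}}+\frac{\kappa\sin^2\vartheta}{2a^2t}.$$
This is positive once $C^2b^2<\kappa/16$. Since $\Gamma_{n+1}$ is finite, one choice of $a$ and $b$ works for all its elements.

**Shrinking the neck.** Choose a smooth concave function $\Phi$ on $[0,\infty)$ that equals $t$ near $0$, equals $a\sqrt t$ on $[1,T]$, and is affine of slope $c>0$ on $[T+1,\infty)$. Put $k=-\Phi''/\Phi\ge0$. For $\lambda>0$, solve
$$\Phi_\lambda''=-(k+\lambda^2)\Phi_\lambda,\qquad\Phi_\lambda(0)=0,\quad\Phi_\lambda'(0)=1,$$
and set $F_\lambda(t)=\lambda\Phi_\lambda(t/\lambda)$.

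As $\lambda\to0$, we have $\Phi_\lambda\to\Phi$ smoothly on $[0,T+1]$. Near $0$ we have $F_\lambda=\sin t$. For $t\ge\lambda(T+1)$,
$$F_\lambda=c_\lambda\sin(t+t_\lambda),\qquad c_\lambda\to c,\quad t_\lambda\to0.$$
On $[0,\ell]$, where $\ell=\pi/2-t_\lambda$, we have $F_\lambda'\ge0$ and $F_\lambda''\le-F_\lambda$. Hence $F_\lambda'^2+F_\lambda^2$ is nonincreasing, and so is at most $1$. It follows that the disc metric
$$dt^2+F_\lambda^2g_0,\qquad 0\le t\le\ell,\tag{5}$$
has $\sec\ge1$.

Extend $h_s$ constantly to all $s\in\mathbb R$, and form a second disc with metric
$$dt^2+F_\lambda^2\,h_{b\log(t/\lambda)},\qquad0\le t\le\ell.\tag{6}$$
Outside $[\lambda,\lambda T]$ it is locally isometric to (5). On that interval, its rescaling by $\lambda^{-2}$ converges smoothly to (4), so its curvature is at least a positive constant times $\lambda^{-2}$. Thus (6) has $\sec\ge1$ for small $\lambda$.

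Glue (6) to (5) by $\sigma$. Since $F_\lambda$ is even about $\ell$, this gives a smooth metric on $\Sigma_\sigma$ with $\sec\ge1$. The two centres are at distance $2\ell\to\pi$.

Outside two balls of radius $O(\lambda)$, the metric is isometric to $dt^2+c_\lambda^2\sin^2t\,g_0$. The manifolds therefore converge to the spherical suspension of $S^n(c)$, and their volumes tend to $c^n\operatorname{vol}(S^{n+1})>0$. This proves (a). ∎

All geodesics from either centre meet at the other at time $2\ell$. So these positively curved metrics also have Durán's pointed wiedersehen property at the two centres.

## 5. Exotic twists

### Dimension seven

Let $G$ act by conjugation on $S^6\subset\operatorname{Im}\mathbb H\oplus\mathbb H$. The formula
$$\theta(p,w)=we^{\pi p}\bar w/|w|^2,\qquad\theta(p,0)=-1,$$
defines a smooth equivariant map $S^6\to G$. By [1, 2], $\sigma_\theta$ generates $\pi_0\mathrm{Diff}^+(S^6)\cong\mathbb Z/28$.

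At the fixed point $(0,-1)$ we have $\theta=1$. Precomposing with a radial homotopy that collapses a small ball to this point deforms $\theta$ equivariantly to a twist. This changes $\sigma_\theta$ by an isotopy. Theorem 1 gives $\Gamma_7=\Theta_7$.

### Higher dimensions

From now on $m\ge3$. Let $G$ act on $\mathbb H$ by left multiplication, on $\mathfrak g$ by conjugation, and trivially on $\mathbb R$. We use two representations of dimension $4m-2$:
$$V=V_0\oplus\mathbb H^{m-2},\qquad V_0=\mathbb R^2\oplus\mathbb H\ \ (\text{type I}),\qquad V_0=\mathfrak g\oplus\mathfrak g\ \ (\text{type II}).$$

Let $S\subset V_0$ be the set of points with infinite isotropy. In type I, $S=\mathbb R^2$ and $V_0\setminus S\cong G\times\mathbb R^3$. In type II, $S$ consists of the linearly dependent pairs, and Gram–Schmidt gives $V_0\setminus S\cong(G/\pm1)\times\mathbb R^3$. Put $\iota=1$ in type I and $\iota=2$ in type II. In both types, $G$ acts freely on $V\setminus V_0$.

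Call a twist *admissible* if it equals $1$ near $S$. Its *degree* is the degree of its restriction $\mathbb R^3\cup\infty\to G$ to the slice above. Thus $\deg\theta^j=j\deg\theta$. Write $v_p$ for the $p$-adic valuation.

**Lemma 5.** *In both types there is an admissible twist of degree*
$$d_m=\prod_{j=1}^{m-2}\operatorname{exponent}\big(\pi_{4j+2}(S^3)\big).$$
*We have $d_3=12$, $d_4=180$, and $v_2(d_m)\le2m-6$ for $m\ge4$.*

*Proof.* A compactly supported map of degree one on the slice extends equivariantly to $V_0$, because the isotropy along the slice is central.

Suppose $\theta$ is given on $V_0\oplus\mathbb H^{j-1}=\mathbb R^{4j+2}$, and let $e$ be the exponent of the finite group $\pi_{4j+2}(S^3)$. There is a smooth, compactly supported, nonequivariant homotopy $\theta_t$ that equals $\theta^e$ for $t$ near $0$ and equals $1$ for $t\ge1$. The formula
$$\theta'(v,tq)=q\,\theta_t(q^{-1}v)\,q^{-1}\qquad(t\ge0,\ q\in G)$$
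defines an admissible twist on $V_0\oplus\mathbb H^j$ extending $\theta^e$. It is smooth at $t=0$ because it equals $\theta(v)^e$ nearby.

Finally, $\pi_6(S^3)=\mathbb Z/12$ and $\pi_{10}(S^3)=\mathbb Z/15$ [5]. By James [3], $4$ annihilates the 2-primary part of $\pi_i(S^3)$ for $i>3$. ∎

Define rational numbers $c_i$ and $e_i$ by
$$\mathcal C(z)=\frac{\sqrt z}{\operatorname{artanh}\sqrt z}=\sum c_iz^i,\qquad \mathcal E(z)=\frac{\sqrt{z(1+z)}}{\operatorname{arsinh}\sqrt z}=\sum e_iz^i.$$
Let $\tilde c_m$ and $\tilde e_m$ be the coefficients of $z^m$ in $\mathcal C/(1+z)$ and $\mathcal E/(1+z)$. Put
$$q_m=2^{2m-1}-1,\qquad J_m=\tilde c_m+2q_me_m,\qquad J_m^\pm=\tfrac12(c_m+c_{m-1})+q_m(\tilde e_m\pm1).$$

**Proposition 6.** *Let $\theta$ be admissible of degree $d\ne0$, and suppose that $\Sigma_{\sigma_\theta}$ is the standard sphere.*

- *In type I, $dJ_m/(2^{2m+1}q_m)$ is an integer. It is even if $m$ is odd.*
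- *In type II, $dJ_m^\pm/(2^{2m+1}q_m)$ is an integer for at least one choice of sign.*

*Proof.* We construct a closed spin orbifold whose Dirac index is, up to sign, the stated number. In type I it is a manifold.

All cohomology is rational. Normalize the characteristic class $x=u^2$ of a principal $G$-bundle so that the associated bundles $\mathbb H_x$ and $\mathfrak g_x$ have Pontryagin roots $(u,u)$ and $(2u)$. Suitably oriented, $\mathbb H_x$ has Euler class $x$.

**Step 1: a domain containing the support.** The invariant rational function
$$|v|^2+1/\det\big(\langle K_i(v),K_j(v)\rangle\big)$$
is proper on $V\setminus S$ and has finitely many critical values. Let $U$ be a large sublevel set. It is an equivariant deformation retract of $V\setminus S$ and contains the support of $\theta$ in its interior. The function is also invariant under reflection in $V_0$. Hence $\partial U$ is transverse to $V_0$, and $U\cap V_0$ is a deformation retract of $V_0\setminus S$.

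Since $S$ has codimension at least $6$, the domain $U$ is simply connected.

The space $S\cup\infty$ has the rational homology of $S^2$. In type II this holds because it is the suspension of $(S^2\times S^1)/\pm1$, which has the rational homology of $S^1$. By Alexander duality, $U$ has the rational homology of $S^{4m-5}$. The Gysin sequence then gives
$$H^*(U/G)=\mathbb Q[x]/(x^{m-1}).$$

**Step 2: a closed orbifold.** Put $U'=U\times[0,1]$. Glue two copies of $U'$ along their boundaries, by $\sigma_\theta$ on $U\times\{1\}$ and by the identity elsewhere. After rounding corners, this is a closed manifold $E$ with a locally free $G$-action.

The map $\sigma_\theta$ is a gauge transformation of $U\to U/G$. So $Q=E/G$ is the ordinary double $Q_1\cup Q_2$ of $U'/G$. It carries two principal $G$-orbibundles: the pullback of $U'\to U'/G$ by the folding map, with class $x$, and $E\to Q$, with class $y$.

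The disc bundle $Z=(E\times\{w\in\mathbb H:|w|\le1\})/G$ has boundary $E$. Stably,
$$TZ=V_x-\mathfrak g_x+\mathbb H_y.\tag{7}$$
In particular $Z$ is spin, since $G$ is simply connected.

Let $\mathbb B\subset V\oplus\mathbb R$ be a large ball containing $U'$, and put
$$D=(\mathbb B\times\{1\le|w|\le2\})/G\cong\mathbb B\times[1,2].$$
Glue this $4m$-disc to $Z$ along the first copy of $U'$, obtaining $W$. Since $U'$ is simply connected, $W$ is spin.

The boundary of $W$ is obtained from the sphere $\partial D$ by removing $U'$ and regluing it with $\sigma_\theta$. It is therefore $\Sigma_{\sigma_\theta}$, up to orientation. By hypothesis we may attach another disc, obtaining a closed spin orbifold $N^{4m}$.

Let $M^4\subset Q$ be the double of $((U\cap V_0)\times[0,1])/G$. It is a connected orientable manifold with $p_1(M)=0$. Its normal bundle in $N$ is
$$\nu=\mathbb H_x^{m-2}\oplus\mathbb H_y.$$
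In type II, $M$ is the whole singular set of $N$, with isotropy acting by $-1$ on $\nu$.

We have $x[M]=0$, since $x$ is pulled back by the fold. We have $y[M]=\pm d$, since the clutching function over $M$ is the restriction of $\theta$ to the slice.

**Step 3: cohomology.** Let $W_0=D\cup Z|_{Q_1}$. By construction, $W_0$ is the quotient of an invariant domain in $V\oplus\mathbb R\oplus\mathbb H$. Its stable tangent bundle is therefore associated with $V-\mathfrak g+\mathbb H$, for a principal orbibundle with some class $\bar x$.

The intersection $W_0\cap Z\simeq U/G$ has no odd cohomology. By Mayer–Vietoris, even-degree classes on $W$ are exactly compatible pairs of classes on $W_0$ and $Z$. Extend $x$ and $y$ to $W$ as $(\bar x,x)$ and $(\bar x,y)$. Then (7) computes the Pontryagin classes of $W$. Since $H^i(N)=H^i(W)$ for $i\le4m-2$, it also computes $p_1(N),\dots,p_{m-1}(N)$.

Put $s=y-x$. This class vanishes on $W_0$. On $Q$ it comes from $Q/Q_1$, which is a suspension. Hence $s^2=0$ on $W$, and so on $N$.

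Restriction $H^4(N)\to H^4(Z)$ is injective, because $H^3(U')=0$. Thus $y$ is the Poincaré dual of the zero section $Q$. On $Q_2$, the projection $V\to\mathbb H^{m-2}$ gives a section of $\mathbb H_x^{m-2}$ with transverse zero set $M\cap Q_2$. For a suitable orientation of $N$, we obtain
$$\int_Nysx^{m-2}=\int_Qsx^{m-2}=\frac d\iota,\qquad\int_Nyx^{m-1}=0.$$
Equivalently,
$$s^2=0,\qquad\int_Nsx^{m-1}=\frac d\iota,\qquad\int_Nx^m=-\frac d\iota.\tag{8}$$

Since $U'$ has no cohomology in degrees $2m-1$ and $2m$,
$$H^{2m}(N)\cong H^{2m}(Q)\cong H^{2m}(Q_1)\oplus H^{2m}(Q_2,\partial Q_2).$$
By Step 1 and Lefschetz duality, this space is zero for odd $m$ and two-dimensional for even $m$. In the latter case it contains the nonzero isotropic vector $sx^{m/2-1}$. Hence $\operatorname{sign}N=0$.

**Step 4: the index.** Consider a multiplicative sequence with characteristic series $\Psi(u)=u/\varphi(u)$. On the formal bundle (7), its total class is
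$$H(u)\Big(1+s\frac{\Psi'(u)}{u\Psi(u)}\Big),\qquad
H(u)=\begin{cases}\Psi(u)^{2m}/\Psi(2u)&\text{in type I},\\ \Psi(u)^{2m-2}\Psi(2u)&\text{in type II}.\end{cases}$$
By (8), its integral is $-d/\iota$ times the coefficient of $u^{2m}$ in $H\,u\varphi'/\varphi$. Writing CT for the constant term, this equals
$$-d\,\mathrm{CT}\frac{\varphi(2u)\varphi'(u)}{2\varphi(u)^{2m+1}}\quad\text{(type I)},\qquad
-d\,\mathrm{CT}\frac{\varphi'(u)}{\varphi(2u)\varphi(u)^{2m-1}}\quad\text{(type II)}.$$
For $L$ take $\varphi=\tanh u$, and for $\hat A$ take $\varphi=2\sinh(u/2)$. Write each constant term as a residue against $du/u$, and change variable to $\tanh u$ or $\sinh(u/2)$ respectively. The results are:

| | $L$ | $\hat A$ |
|---|---|---|
| type I | $-d\,\tilde c_m$ | $-d\,2^{-2m}e_m$ |
| type II | $-\frac d2(c_m+c_{m-1})$ | $-d\,2^{-2m-1}\tilde e_m$ |

The coefficients of $p_m$ in $L_m$ and $\hat A_m$ are $2^{2m}q_m|B_{2m}|/(2m)!$ and $-|B_{2m}|/(2\,(2m)!)$, where $B_{2m}$ is the Bernoulli number. So
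$$\hat A_m+\frac{L_m}{2^{2m+1}q_m}$$
does not involve $p_m$. The table therefore computes its true integral over $N$.

In type I, the signature theorem gives $\int L_m=0$. The Dirac index is then $-dJ_m/(2^{2m+1}q_m)$. It is even when $4m\equiv4\pmod8$.

In type II, use Kawasaki's orbifold signature and index theorems [4]. They add to each integral one half of the Atiyah–Singer fixed point term for $-1$ acting on $\nu$.

The signature term is a multiple of the Euler class of $\nu$. It vanishes because $\operatorname{rank}\nu=4m-4>4$. If $w_i$ are the Pontryagin roots of $\nu$, the Dirac term is
$$\pm\frac12\int_M\hat A(M)\prod_{i=1}^{2m-2}\frac1{2\cosh(w_i/2)}
=\mp2^{1-2m}\,\frac{p_1(\nu)[M]}8.$$
Since $p_1(\nu)=2y+2(m-2)x$, this has absolute value $|d|\,2^{-2m-1}$. The index is therefore $-dJ^\pm_m/(2^{2m+1}q_m)$ for one choice of sign. ∎

## 6. Proof of part (b)

Take $\theta$ from Lemma 5, and let $\omega$ be the order of $\Sigma_{\sigma_\theta}$. By Theorem 1, this sphere lies in $\Gamma_{4m-1}$. Proposition 6 applies to $\theta^\omega$, which has degree $\omega d_m$.

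### The coefficients

The classical expansion
$$\frac1{\mathcal E(z)}=\sum_i(-1)^i\frac{2^i\,i!}{(2i+1)!!}z^i$$
shows that $1/\mathcal E(z/2)\equiv1+z\pmod2$. Hence
$$v_2(e_i)=i\quad\text{for all }i.$$
It also gives
$$e_0,\dots,e_4=1,\ \tfrac23,\ -\tfrac4{45},\ \tfrac8{189},\ -\tfrac{368}{14175}.$$
Substituting $z=\tanh^2u$ shows that
$$\mathcal C(z)=(1-z)\,\mathcal E\Big(\frac z{1-z}\Big)=\sum_ie_iz^i(1-z)^{1-i}.\tag{9}$$
Dividing by $1+z$ gives the 2-adic congruence
$$\tilde c_m\equiv(-1)^m\tfrac43-\tfrac4{45}\mathbf 1_{m\text{ even}}+\tfrac8{189}\Big\lfloor\frac{m-1}2\Big\rfloor\pmod{16}.\tag{10}$$

### An element of order four

**The cases $m=3,4$.** Use type I. Formula (9) gives $J_3=4/3$ and $J_4=-16/3$.

For $m=3$, Proposition 6 says that $\omega/248$ is even, so $496\mid\omega$. This also proves the assertion about $\Gamma_{11}$. For $m=4$, it says that $15\omega/1016$ is an integer, so $1016\mid\omega$.

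**The case $m\ge5$, $4\nmid m$.** Use type I. We have $v_2(2q_me_m)=m+1$. By (10), $v_2(J_m)=2$ for odd $m$, and $v_2(J_m)=3$ for $m\equiv2\pmod4$. Therefore
$$v_2(\omega)+(2m-6)+3\ge2m+1,$$
and $16\mid\omega$.

**The case $m=4+4j$, $j\ge1$.** Use type II, and put $l=m-3=1+4j$. By (9),
$$c_m+c_{m-1}=\sum_{i\ge2}e_i\left[\binom{l+1}{i-2}+\binom l{i-2}\right].$$
Modulo $128$, this is
$$2e_2+(2l+1)e_3+l^2e_4+\frac{l(l-1)(2l-1)}6e_5+\frac{l(l-1)^2(l-2)}{12}e_6.$$
At $j=0$ it equals $-1088/14175\equiv64$. For general $j$, the $e_3$ and $e_5$ terms each change by $64j$ modulo $128$, and the other terms do not change. Hence
$$\tfrac12(c_m+c_{m-1})\equiv32\pmod{64}.$$
Also, since $16672=32\cdot521$ and $v_2(e_5)=5$,
$$\tilde e_m+1\equiv1+\sum_{i\le5}(-1)^ie_i=\tfrac{16672}{14175}-e_5\equiv0\pmod{64}.$$
Thus $v_2(J_m^+)=5$ and $v_2(J_m^-)=1$. For either sign, Proposition 6 gives
$$v_2(\omega)+(2m-6)+5\ge2m+1,$$
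so $4\mid\omega$.

In every case, $\Gamma_{4m-1}$ contains an element of order $4$.

### The orders are unbounded

Let $p>7$ be a prime with $p\equiv7\pmod8$. We find a dimension in which the type I twist has order divisible by $p$.

Put $h=(p-1)/2$ and $r=(p+1)/4<h$. Consider $m=r+ah$ with $0\le a\le r$. Then $2m-1=(2a+1)h$. Since $2$ is a square modulo $p$, we have $p\mid q_m$.

By Toda [5, Chapter XIII], for odd $k<2p(p-1)-2$, the $p$-primary part of $\pi_{3+k}(S^3)$ is $\mathbb Z/p$ when $k\equiv-1\pmod{2(p-1)}$, and is zero otherwise. All the groups in Lemma 5 lie in this range. Hence $v_p(d_m)\le a$.

We have $1/\mathcal C=\sum z^i/(2i+1)$ and $2m+1<p^2$. So, modulo $z^{m+1}$,
$$1/\mathcal C=P_0+p^{-1}z^hP_1,$$
where $P_0,P_1$ are $p$-integral, and $P_0\equiv1/\mathcal C$ and $P_1\equiv1$ modulo $z^h$. Inverting gives
$$\mathcal C\equiv\sum_{i=0}^a(-p)^{-i}z^{ih}P_1^iP_0^{-i-1}\pmod{z^{m+1}}.$$
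Thus $v_p(c_i)\ge-a$ for $i\le m$. By (9), $e_m$ is an integer combination of these $c_i$, so $v_p(e_m)\ge-a$. Since $p\mid q_m$,
$$(-p)^aJ_m\equiv(-p)^a\tilde c_m\equiv[z^r]\,\frac{\mathcal C(z)^{a+1}}{1+z}\pmod p.$$

The right side is a polynomial in $a$ over $\mathbb F_p$ of degree $r$, with leading coefficient $(-1/3)^r/r!\ne0$. It is therefore nonzero for some $a\in\{0,\dots,r\}$. For this $a$ we have $v_p(d_mJ_m)\le0$, and Proposition 6 forces $p\mid\omega$.

There are infinitely many such primes. This completes the proof of the Main Theorem. ∎

**What remains open.** The theorem does not determine all positively curved homotopy spheres. In particular, it does not treat the Kervaire spheres or the generator of $\Theta_{11}$. Some restriction is necessary, since Hitchin's exotic spheres do not even admit positive scalar curvature.

## References for results quoted in the proofs

1. C. Durán, *Pointed Wiedersehen metrics on exotic spheres and diffeomorphisms of $S^6$*, Geom. Dedicata 88 (2001).
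2. U. Abresch, C. Durán, T. Püttmann, A. Rigas, *Wiedersehen metrics and exotic involutions of Euclidean spheres*, J. reine angew. Math. 605 (2007).
3. I. M. James, *On the suspension sequence*, Ann. of Math. 65 (1957).
4. T. Kawasaki, *The signature theorem for V-manifolds*, Topology 17 (1978); *The index of elliptic operators over V-manifolds*, Nagoya Math. J. 84 (1981).
5. H. Toda, *Composition Methods in Homotopy Groups of Spheres*, Ann. of Math. Studies 49 (1962).
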